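\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\hgt}{\operatorname{ht}}

\title{Hunt processes on continuum trees by the Lyapunov method and the scaling limit of the Aldous chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph{Abstract.}
In 1999 Aldous conjectured that the Markov chain which removes and reinserts a random leaf of a binary tree has a diffusion on continuum trees as its scaling limit. Convergence of processes is known in a weak topology that ignores distances. In the Gromov--Hausdorff--Prokhorov (GHP) topology, convergence is known for the finite dimensional distributions of the stationary chain. We prove the functional limit theorem in the GHP topology, in stationarity and, at positive times, from arbitrary initial trees. The limit is a continuous image of a Hunt process, and we characterize the initial states from which it starts continuously. The same results hold for the down-up chains of the alpha-gamma family. In particular, we construct Markov processes with GHP-continuous paths whose stationary laws are the stable trees and Ford's trees. The proof adapts a method of Beznea, C\^impean and R\"ockner: we build a Lyapunov function, given by a potential, on whose compact sublevel sets the metric tree depends continuously on the weak state.

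\medskip
\noindent
{\bf Mathematics Subject Classification (2020):} 60J25, 60J45, 60J60, 60J80, 60F17, 05C05.

\section{Introduction}

Scaling limits of a single large random tree are well understood. A uniform binary tree with $n$ leaves and edges of length $n^{-1/2}$ converges to a multiple of the Brownian continuum random tree \cite{Al93}, and similar theorems lead to stable and other self-similar trees \cite{Ma08,CFW09,HM12,CH13}. Much less is known for trees which evolve in time. The basic example is the {\it Aldous chain} \cite{Al00}: at each step a uniformly chosen leaf is deleted and then attached to a uniformly chosen edge. Its relaxation time is of order $n^2$ \cite{Al00,Sc02}. Aldous \cite{Al99} conjectured that, on this time scale, the chain converges to a diffusion on continuum trees.

There are two main contributions to this problem. L\"ohr, Mytnik and Winter \cite{LMW20} discard the metric and retain the shapes of the subtrees spanned by finitely many sampled leaves. They obtain a compact state space, a Feller diffusion and a functional limit theorem. Forman, Pal, Rizzolo and Winkel \cite{FPRW23} use consistent systems of interval partition evolutions to construct a stationary Markov process of rooted real trees with GHP-continuous paths. They show that the stationary chain converges to it in the sense of finite dimensional distributions, and that it is not strong Markov. To the best of our knowledge, the following questions have remained open.
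\begin{enumerate}[(i)]
\item Does the chain converge as a process in the GHP topology, and what happens outside stationarity?
\item Is there a state space on which the limit is strong Markov and has continuously varying distances? From which states does it start continuously?
\item Do such processes exist for other continuum trees, notably the stable ones? Discrete chains are studied in \cite{So}, and limits without a metric in \cite{NW20,Ga}.
\end{enumerate}

A rough count shows the difficulty. A path with about $\sqrt n$ edges gains or loses an edge about $n^{3/2}$ times during $n^2$ steps, and each time its length changes by $n^{-1/2}$. Its quadratic variation is therefore of order $\sqrt n$, so the usual martingale criteria for tightness do not apply to distances. Moreover, distances are nowhere near continuous in the topology of sampled shapes.

{\it The problem is thus to pass from a weak topology, in which the dynamics is tractable, to a stronger one, at all times simultaneously. We do this by potential theory, and answer questions (i)--(iii).}

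The idea comes from the work of Beznea, C\^impean and R\"ockner \cite{BCR24} on generalized Mehler semigroups in a Hilbert space. They construct the process in the weak topology and then pass to the norm topology on the sublevel sets of a Lyapunov function. That function is the potential of a weighted series of high powers of the coordinates in an eigenbasis, and taking the potential costs each term only one power of the eigenvalue. In our setting the role of a coordinate is played by the GHP distance between a sample of $2k$ leaves and a subsample of $k$ leaves. A sample of size $k$ is refreshed at a rate of order $k^2$, so the potential costs a factor $k^2$. This loss is absorbed by taking a high power of the distance, provided that the distance decays polynomially in $k$. No estimate on the time increments of distances is needed, and neither is reversibility.

The general result is Theorem \ref{thm:general}. It is applied in Theorem \ref{thm:ag} to the alpha-gamma trees of \cite{CFW09}, and in Corollary \ref{coro:aldous} to the Aldous chain. The algebraic ingredients are not new. Commutation relations between up and down steps, and the Feller limits they produce, go back to \cite{BO09,Fu09}; see also \cite{FR}, and \cite{LMW20,NW20,Ga} for trees. The representation of the semigroup by a death process is of the type found in \cite{EG93}. Urn methods for growing trees are used, for instance, in \cite{CFW09,CH13}. We prove the versions that we need.

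The paper is organized as follows. Section \ref{S:weak} introduces the two topologies and constructs the process in the weak one. Section \ref{S:Hunt} contains the Lyapunov function and the general theorem. In Section \ref{S:ag} we verify its hypotheses for alpha-gamma trees and return to the Aldous chain.

\section{Trees, down-up chains and the weak topology}\label{S:weak}

Discrete trees are finite, have no vertex of degree two, and are considered up to isomorphism. We work either with unrooted or with rooted trees. A root is a distinguished vertex of degree one which is not counted as a leaf. A tree with $n$ leaves has at most $2n$ vertices. For a set $A$ of leaves of $\bt$, let $\bt|_A$ be the subtree spanned by $A$ (and the root), with the vertices of degree two suppressed. Its vertices are regarded as vertices of $\bt$.

In a rooted tree, $u$ is {\it above} $v$ if $v$ lies on the path from the root to $u$, endpoints included, and $u\wedge v$ is the highest common ancestor. Let $H(v)$ be the graph distance from $v$ to the root, $N(v)$ the number of leaves above $v$, and $\hgt(\bt):=\max_vH(v)$. Since $\sum_{v\neq \rm root}N(v)\le n\hgt(\bt)$, the Cauchy--Schwarz inequality gives
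\begin{equation}\label{eq:CS}
\sum_{v\ne\rm root}N(v)^{1/2}\le n\,(2\hgt(\bt))^{1/2}.
\end{equation}
Constants $c,C$ may change from line to line, and $\|\cdot\|_q$ is the $L^q$-norm of a random variable.

\paragraph{The GHP topology.}
Let $\M$ be the set of isomorphism classes of (rooted) compact metric spaces with a probability measure. The GHP distance $d$ between two such spaces is the infimum of the $\varepsilon>0$ for which there are a correspondence of distortion at most $2\varepsilon$ (pairing the roots) and a coupling of the measures giving it mass at least $1-\varepsilon$. The space $(\M,d)$ is complete and separable, and the real trees form a closed subset; see \cite[Section 6]{Mi09} and \cite{ADH13}. The diameter is $2$-Lipschitz on $\M$.

We use two elementary facts, in which $W_1$ denotes the Wasserstein distance.
\begin{enumerate}
\item[(G1)] Let $\varphi$ be a root preserving map between finite (pseudo)metric probability spaces $(Y,\mu)$ and $(Y',\mu')$. If it has distortion at most $\varepsilon$ and $\varepsilon$-dense image, and $W_1(\varphi_*\mu,\mu')\le\varepsilon^2$, then $d(Y,Y')\le2\varepsilon$. To see this, pair $y$ with all points within $\varepsilon$ of $\varphi(y)$ and use Markov's inequality.
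\item[(G2)] For probabilities $\mu,\mu'$ on the vertices of a rooted tree with edge lengths at most $a$,
\[
W_1(\mu,\mu')\le a\sum_{v\ne\rm root}\big|(\mu-\mu')(\{u: u\text{ is above }v\})\big|.
\]
\end{enumerate}

Fix $\gamma\in(0,1)$. For a tree $\bt$ with $n$ leaves, let $\iota\bt\in\M$ be the real tree with edges of length $n^{-\gamma}$ and the uniform measure on the leaves. Put $h(\bt):=\operatorname{diam}(\iota\bt)$. Replacing $\iota\bt$ by its vertex set changes it by at most $n^{-\gamma}$.

A {\it move} deletes one leaf and attaches a new one to an edge or a branch point. It changes the graph distances between the surviving vertices by at most $2$ and displaces a mass $1/n$. Hence
\begin{equation}\label{eq:move}
d(\iota\bt,\iota\bt')\le Cn^{-\gamma}\quad\text{if $\bt'$ is obtained from $\bt$ by one move.}
\end{equation}

\paragraph{The weak topology.}
For $n\ge2$ let $\T_n$ be a non-empty set of trees with $n$ leaves, the family being stable under deletion of leaves. Note that $\T_2$ is a singleton. For $x\in\T_n$ put $|x|:=n$. For $2\le k\le n$ let $x_k$ be the law of $x|_A$, where $A$ is a uniform set of $k$ leaves, and put $x_k:=0$ for $k>n$. A random tree with law $x_k$ is a {\it $k$-sample} of $x$.

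The map $x\mapsto(1/|x|,(x_k)_{k\ge2})$ embeds $\bigcup_n\T_n$ in a countable product of compact intervals. Let $E$ be the closure of the image, and $K:=E\setminus\bigcup_n\T_n=[\,|x|=\infty\,]$. Both spaces are compact and metrizable, and finite trees are isolated in $E$. We call this topology {\it weak}. The functions
\[
\Phi_f(x):=x_k(f),\qquad f:\T_k\to\mathbb R,
\]
are continuous on $E$.

Independent uniform sets of $k$ and $l$ leaves out of $n$ intersect with probability at most $kl/n$. Letting $n\to\infty$, we obtain:
\begin{enumerate}
\item[(S)] If $x\in K$ and the leaves of a $(k+l)$-sample of $x$ are split uniformly into sets of sizes $k$ and $l$, then the two subtrees have joint law $x_k\otimes x_l$.
\end{enumerate}

\paragraph{Down-up chains.}
Let $D_n$ be the kernel from $\T_n$ to $\T_{n-1}$ which deletes a uniform leaf. Let $U_n$ be a Markov kernel from $\T_n$ to $\T_{n+1}$ which attaches a leaf to an edge or a branch point. Kernels are composed from left to right, and we put
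\[
D_{n,k}:=D_n\cdots D_{k+1},\qquad U_{k,n}:=U_k\cdots U_{n-1}.
\]
The chain with transitions $U_n$ is the {\it growth chain}. Its law at size $n$, when started in $\T_2$, is denoted by $\pi_n$. The {\it down-up chain} on $\T_n$ has transition matrix $D_nU_{n-1}$. We run it at rate $r_n$, that is, with generator
\[
L_n:=r_n(D_nU_{n-1}-I),\quad n\ge3,\qquad L_2:=0.
\]
Throughout Sections \ref{S:weak} and \ref{S:Hunt} we assume:

\medskip
\noindent
$\mathbf{(H_c)}$. Each $\pi_n$ has full support, $0=r_2<r_3\le r_4\le\cdots$, $r_n/n^2\to1$, and
\begin{equation}\label{eq:comm}
U_nD_{n+1}=I+L_n/r_{n+1},\qquad n\ge2.
\end{equation}

\medskip
Let $(M^n_t)_{t\ge0}$ be the death process which starts at $n$ and jumps from $m$ to $m-1$ at rate $r_m$.

\begin{prop}\label{prop:alg}
The following assertions hold for $2\le l\le k\le n$.
\begin{enumerate}[(i)]
\item $L_nD_{n,k}=D_{n,k}L_k$, $\;U_{k,n}L_n=L_kU_{k,n}$, $\;\pi_nL_n=0$, and $\pi_nD_{n,k}=\pi_k$.
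\item $U_{l,n}D_{n,k}=\prod_{j=k+1}^n(I+L_l/r_j)\;U_{l,k}$.
\item $e^{tL_n}=\sum_{m}\PP(M^n_t=m)\,D_{n,m}U_{m,n}$.
\item For $q\ge1$ and $m\ge3$ we have $\PP(M_t^n\ge m)\le C_q(mt)^{-q}$ and $\EE(M^n_t)^q\le C_q(1+t^{-q})$. If $2m\le n$, then $\PP(M^n_t<m)\le(tr_{2m})^m$. Finally, $tM^n_t\to1$ in probability as $t\to0$ and $nt\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
(i). By \eqref{eq:comm},
\[
L_{n+1}D_{n+1}=r_{n+1}D_{n+1}(U_nD_{n+1}-I)=D_{n+1}L_n,
\]
and similarly $U_nL_{n+1}=L_nU_n$. Iterating gives the first two identities. Hence $\pi_nL_n=\pi_2L_2U_{2,n}=0$, and $\pi_{n+1}D_{n+1}=\pi_nU_nD_{n+1}=\pi_n$.

(ii). Iterate the identity $U_{l,n}D_n=U_{l,n-1}(I+L_{n-1}/r_n)=(I+L_l/r_n)U_{l,n-1}$.

(iii). Put $J_m:=D_{n,m}U_{m,n}$. Then $J_n=I$, and by (i) we have $L_nJ_2=0$ and $L_nJ_m=r_m(J_{m-1}-J_m)$ for $m\ge3$. So both sides of (iii) solve $Q'=L_nQ$, $Q(0)=I$.

(iv). We have $[M^n_t\ge m]=[\zeta>t]$, where $\zeta=\sum_{j=m}^ne_j/r_j$ and the $e_j$ are independent standard exponential variables. By Minkowski's inequality $\|\zeta\|_q\le C_q/m$. This gives the tail bound for every $q$, and hence the moments. If $\zeta\le t$, then $e_j\le tr_{2m}$ for $m\le j<2m$, which gives the third bound. For the last claim take $m\sim c/t$, with $c>0$ arbitrary. Then $\zeta$ has mean $(1+o(1))/m$ and variance $O(m^{-3})$, and Chebyshev's inequality applies.
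\end{proof}

\begin{prop}\label{prop:feller}
There is a Feller semigroup $(P_t)_{t\ge0}$ on $E$ which equals $e^{tL_n}$ on $\T_n$, leaves $K$ invariant, and satisfies
\begin{equation}\label{eq:dual}
P_t\Phi_f=\Phi_{e^{tL_k}f},\qquad f:\T_k\to\mathbb R.
\end{equation}
The associated Hunt process $(X,\PP^x)$ has the following properties.
\begin{enumerate}[(i)]
\item If $\nu_n\to\nu$ weakly, then $\PP^{\nu_n}\to\PP^\nu$ on the Skorokhod space. For $x\in K$ the paths are $\PP^x$-a.s. continuous.
\item $\pi_n$ converges to an invariant law $\pi$ on $K$. We have $P_t(x,\cdot)\ll\pi$ for $x\in K$ and $t>0$, and $\sup_{x\in K}\|P_t(x,\cdot)-\pi\|_{TV}\to0$ as $t\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
By (S), the restrictions to $K$ of the functions $\Phi_f$ span an algebra. It contains the constants and separates points, so it is dense in $C(K)$. The complement of a neighbourhood of $K$ is finite. Therefore the span $\mathcal A$ of the $\Phi_f$ and of the indicators of finite trees is dense in $C(E)$.

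On the dense set $\bigcup_n\T_n$, formula \eqref{eq:dual} follows from Proposition \ref{prop:alg}, (i). Thus the chains define a positive contraction semigroup on $\mathcal A$. It is strongly continuous, since $\mathcal A$ is a union of finite dimensional invariant subspaces, and so it extends to a Feller semigroup on $C(E)$. It fixes the function $1/|x|$, hence $K$ is invariant.

(i). The law of a Feller process depends continuously on its initial law \cite[Theorem 4.2.5]{EK86}. If $\T_n\ni x^n\to x$, then under $\PP^{x^n}$ the jumps of $\Phi_f(X)$ are at most $2k\|f\|_\infty/n$. So the limit has continuous paths.

(ii). The convergence follows from $\pi_n(\Phi_f)=\pi_k(f)$ for $n\ge k$, and invariance passes to the limit. Since the laws $\pi_j$ have full support, Proposition \ref{prop:alg}, (iii) gives for every $m$
\[
\PP(M^n_t=2)\,\pi_n\le P_t(x^n,\cdot)\le c_m\pi_n+\rho_{n,m}.
\]
Here $c_m$ does not depend on $n$, and $\rho_{n,m}$ is a measure of mass $\PP(M^n_t>m)$. Take weak limits along a subsequence and use Proposition \ref{prop:alg}, (iv).
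\end{proof}

We record two consequences of \eqref{eq:dual}. Since $L_k+r_kI$ has non-negative entries,
\begin{equation}\label{eq:lower}
P_t\Phi_f\ge e^{-r_kt}\Phi_f\qquad\text{for } f:\T_k\to[0,\infty).
\end{equation}
Moreover, by Proposition \ref{prop:alg}, (iii):
\begin{enumerate}
\item[(R)] For $k\le|x|$, a $k$-sample of $X_t$ under $\PP^x$ has the law of the tree obtained by drawing $M=M^k_t$, taking an $M$-sample of $x$, and growing it to size $k$.
\end{enumerate}

\paragraph{Random subtrees of a fixed tree.}
The next result does not involve the dynamics. It is used only to describe the behaviour at time zero.

\begin{prop}\label{prop:sub}
Let $R,\varepsilon,q>0$ and $\eta\in(0,1/2]$. The following assertions hold uniformly in the tree $\bt$.
\begin{enumerate}[(i)]
\item If $\bt$ has $2k$ leaves, which are split uniformly into sets $A,B$ of size $k$, then
\[
\PP\big(d(\iota(\bt|_A),\iota(\bt|_B))>\varepsilon,\ h(\bt|_B)\le R\big)=O(k^{-q}).
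\]
\item Let $\bt$ have $n$ leaves and $h(\bt)\le R$, and let $A$ be a uniform set of $k\ge(1-\eta)n$ leaves. Then $d(\iota\bt,\iota(\bt|_A))\le C(1+R)\eta^{1/2}$ with probability tending to $1$ as $n\to\infty$, uniformly in $k$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $\bt$ is rooted, because attaching a root changes each subtree by one pendant edge. Let $v$ be a vertex other than the root. For each of the $H(v)-1$ branch points $u$ strictly below $v$, call the set of leaves $i$ with $i\wedge v=u$ a {\it bush} of $v$. Let $H_A(v)$ be the number of bushes of $v$ which meet $A$, with $H_A({\rm root})=0$. Let $N_A(v)$ be the number of leaves of $A$ above $v$. Then $H_A$ increases by $0$ or $1$ along each edge, and a non-root vertex $v$ of $\bt|_A$ has height $H_A(v)+1$ in that tree.

(i). Put $\theta:=\gamma/8$. Suppose first that the leaves are assigned to $A$ or $B$ by independent fair coins. Then $H_A(v)-H_B(v)$ and $N_A(v)-N_B(v)$ are sums of at most $H(v)$, respectively $N(v)$, independent symmetric variables bounded by $1$. The event $[|A|=k]$ has probability at least $1/(2k+1)$. By Hoeffding's inequality \cite{Ho63}, for the uniform split and outside an event of probability $O(k^{-q})$,
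\begin{equation}\label{eq:hoeff}
|H_A(v)-H_B(v)|\le k^\theta H(v)^{1/2},\qquad|N_A(v)-N_B(v)|\le k^\theta N(v)^{1/2}\qquad\text{for all }v.
\end{equation}

Assume \eqref{eq:hoeff} and $h(\bt|_B)\le R$. The vertices with $N(v)>k^{2\theta}$ form a subtree $\bt^*$ containing the root. By \eqref{eq:hoeff}, each of them has leaves of both $A$ and $B$ above it. Let $\varphi(v)$ be the highest ancestor of $v$ in $\bt^*$. Since $N$ strictly increases along the path from $v$ down to $\varphi(v)$, this path has at most $k^{2\theta}$ edges. For $v\in\bt^*$,
\[
H(v)\le1+H_A(v)+H_B(v)\le1+2Rk^\gamma+k^\theta H(v)^{1/2}.
\]
It follows that $\hgt(\bt)\le Ck^\gamma$.

Give $\bt^*$ the tree pseudometric with height function $k^{-\gamma}H_A$. The map $\varphi$ commutes with $\wedge$. So its restrictions to the vertex sets of $\iota(\bt|_A)$ and $\iota(\bt|_B)$ have distortion $O(k^{\theta-\gamma/2})$. Their images are $O(k^{\theta-\gamma/2})$-dense. Indeed, if $v\in\bt^*$ and $w$ is the lowest vertex of $\bt|_A$ above $v$, then $\varphi(w)$ is above $v$ and $H_A(\varphi(w))=H_A(v)$; the same holds for $B$.

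By (G2), \eqref{eq:hoeff} and \eqref{eq:CS}, the images of the two leaf measures are at $W_1$-distance at most
\[
k^{-\gamma+\theta-1}\sum_{v\ne\rm root}N(v)^{1/2}=O(k^{\theta-\gamma/2}).
\]
Two applications of (G1) give $d(\iota(\bt|_A),\iota(\bt|_B))\le\varepsilon$ for large $k$.

(ii). Choose one leaf in each bush of $v$. The number of chosen leaves outside $A$ is hypergeometric, with at most $Rn^\gamma$ trials and mean at most $\eta Rn^\gamma$. By Hoeffding's inequality, with probability tending to $1$, no vertex has more than $\eta(1+R)n^\gamma$ bushes which miss $A$.

On this event, and for large $n$, the inclusion of the vertices of $\iota(\bt|_A)$ in $\iota\bt$ has distortion at most $C(1+R)\eta$. Its image is $C(1+R)\eta$-dense, since a vertex at graph distance $\ell$ from its highest ancestor in $\bt|_A$ has at least $\ell-2$ bushes which miss $A$. The leaf measures are at $W_1$-distance at most $R\eta$. We conclude by (G1).
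\end{proof}

\section{Construction of Hunt processes in the GHP topology}\label{S:Hunt}

In addition to $\mathbf{(H_c)}$, we assume in this section that the growth chain converges at a polynomial rate.

\medskip
\noindent
$\mathbf{(H_g)}$. There is $\kappa\in(0,\gamma]$ such that, for all $q\ge1$, $2\le m\le n$ and $\bs\in\T_m$, a tree $T_n$ with law $U_{m,n}(\bs,\cdot)$ satisfies
\[
\|d(\iota\bs,\iota T_n)\|_q\le C_q\,m^{-\kappa}(1+h(\bs))^{1/2}.
\]

\noindent
Since the diameter is $2$-Lipschitz, this implies
\begin{equation}\label{eq:diam}
\|1+h(T_n)\|_q\le C_q(1+h(\bs)).
\end{equation}

\begin{defi}
For a finite tree $x$ put $F(x):=\iota x$. For $x\in K$ let $S_k$ be a $k$-sample of $x$. If $\iota S_{2^j}$ converges in probability to a deterministic point of $\M$, we denote this point by $F(x)$. We put
\[
K_*:=\{x\in K:\ \iota S_k\text{ converges in probability to a deterministic limit as }k\to\infty\}.
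\]
The {\rm strong topology} on $K_*$ is the one generated by the weak topology and the map $F:K_*\to\M$.
\end{defi}

The law of $\iota S_k$ depends continuously on $x$. Hence $K_*$ and $F$ are Borel, and the two topologies on $K_*$ have the same Borel sets.

Hypothesis $\mathbf{(H_g)}$ concerns growth, whereas $F$ is defined by sampling. In general these operations are not time reversals of each other. The commutation relation allows us to pass from the first to the second.

\begin{prop}\label{prop:sample}
Let $2\le k\le n$, $2\le m\le\lceil\sqrt k\rceil$ and $\bs\in\T_m$. Let $T$ have law $U_{m,n}(\bs,\cdot)$, and let $S$ be a $k$-sample of $T$. Then
\[
\|d(\iota T,\iota S)\|_q\le C_q\,k^{-\kappa/2}(1+h(\bs)),\qquad q\ge1.
\]
\end{prop}

\begin{proof}
Put $l:=\lceil\sqrt k\rceil\le k$. By conditioning on the growth chain at size $l$ and using \eqref{eq:diam}, we may assume that $m=l$. Then $\mathbf{(H_g)}$ gives the required bound for $d(\iota\bs,\iota T)$, and it remains to bound $d(\iota\bs,\iota S)$.

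By Proposition \ref{prop:alg}, (ii), $S$ has the law of a tree grown to size $k$ from $\bs'$, where $\bs'$ is obtained from $\bs$ by $\mathcal N$ moves. Here $\mathcal N$ is a sum of independent Bernoulli variables with parameters $r_l/r_j$, $k<j\le n$. Its mean is at most $Cl^2/k\le C$, so all its moments are bounded. By \eqref{eq:move},
\[
d(\iota\bs,\iota\bs')\le C\mathcal Nl^{-\gamma},\qquad h(\bs')\le h(\bs)+C\mathcal N.
\]
Now apply $\mathbf{(H_g)}$ with initial tree $\bs'$.
\end{proof}

\paragraph{The Lyapunov function.}
Fix $p:=8/\kappa$ and $b:=2p+8$. For $j\ge1$ and $x\in E$, let $S'$ be a $(2^{j+1}\wedge|x|)$-sample of $x$, and let $S$ be a $(2^j\wedge|x|)$-sample of $S'$. Define
\begin{equation}\label{eq:V}
g_j(x):=\EE\,d(\iota S,\iota S')^p,\qquad g:=\sum_{j\ge1}8^jg_j,\qquad V:=\int_0^\infty e^{-t}P_tg\,dt.
\end{equation}
On the invariant set $[\,|x|\ge2^{j+1}]$ we have $g_j=\Phi_{f_j}$ for some $f_j\ge0$ on $\T_{2^{j+1}}$. The complement consists of finitely many isolated points, so $g_j\in C(E)$.

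\begin{prop}\label{prop:V}
The following assertions hold.
\begin{enumerate}[(i)]
\item The sets $[V\le R]$ are weakly compact. For every initial law $\nu$ and all $t_1,R>0$,
\begin{equation}\label{eq:nest}
\PP^\nu\Big(\sup_{t\le t_1}V(X_t)>R\Big)\le e^{t_1}\nu(V)/R.
\end{equation}
\item $V\ge c\sum_{j\ge1}2^jg_j$.
\item On $E$ we have $P_tg_j\le C(1+t^{-b})2^{-4j}$ and $P_tV\le C(1+t^{-b})$ for $t>0$. In particular, $\pi(V)+\sup_n\pi_n(V)<\infty$.
\item $F$ is defined on $[V<\infty]$, and it is weakly continuous on each $[V\le R]$.
\end{enumerate}
\end{prop}

\begin{proof}
(i). Let $V_J$ be the potential of the $J$-th partial sum of $g$. It is continuous, and $e^{-t}V_J(X_t)$ is a right continuous non-negative supermartingale. Since $V_J\uparrow V$, the function $V$ is lower semicontinuous, and \eqref{eq:nest} follows from the maximal inequality for supermartingales.

(ii). With $k=2^{j+1}$ we have $P_tg_j\ge e^{-r_kt}g_j$ on $E$. For $|x|\ge k$ this is \eqref{eq:lower}. For $|x|<k$ it holds because the chain jumps at rate at most $r_k$. Hence $V\ge\sum_j8^j(1+r_{2^{j+1}})^{-1}g_j$, which proves (ii).

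(iii). Put $k:=2^j$. We may assume that $|x|>k$, since otherwise $P_tg_j(x)=0$. Put $n:=2k\wedge|x|$. By (R), $P_tg_j(x)=\EE\,d(\iota T,\iota S)^p$, where $T$ is grown to size $n$ from a tree $S_M$ with $M=M^n_t$ leaves, and $S$ is a $k$-sample of $T$.

Condition on $M$ and $S_M$. If $M\le\sqrt k$, then Proposition \ref{prop:sample} and $h(S_M)\le2M$ bound the conditional expectation by $Ck^{-4}M^p$. If $M>\sqrt k$, we use the trivial bound $Ck^p\le Ck^{-4}M^b$. Thus $P_tg_j(x)\le Ck^{-4}\EE M^b$, and Proposition \ref{prop:alg}, (iv) gives the first claim. Summation over $j$ gives the second, and invariance gives the last.

(iv). Let $V(x)<\infty$. By Kolmogorov's extension theorem there are $(2^j\wedge|x|)$-samples $S^{(j)}$ of $x$ such that each is a sample of the next. By (ii), $\sum_jg_j(x)^{1/p}<\infty$. So $\iota S^{(j)}$ converges a.s. to some $Y\in\M$, and
\begin{equation}\label{eq:rate}
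\|d(\iota S^{(J)},Y)\|_p\le\sum_{j\ge J}g_j(x)^{1/p}\le C\,V(x)^{1/p}2^{-J/p}.
\end{equation}
If $x$ is finite, then $Y=\iota x$. If $x\in K$, split $S^{(j+1)}$ into two halves. By (S) they are independent $2^j$-samples of $x$, and their distance has $L^p$-norm at most $2g_j(x)^{1/p}\to0$. Therefore two independent copies of $Y$ coincide a.s. So $Y$ is deterministic and equals $F(x)$.

Let $\psi$ be a bounded Lipschitz function on $\M$. By \eqref{eq:rate}, $\psi\circ F$ is the uniform limit on $[V\le R]$ of the continuous functions $x\mapsto\EE\,\psi(\iota S^{(J)})$. Hence $F$ is continuous on this set.
\end{proof}

\begin{thm}[Construction and functional limit theorem]\label{thm:general}
Assume $\mathbf{(H_c)}$ and $\mathbf{(H_g)}$.
\begin{enumerate}[(i)]
\item For every $x\in K$, $\PP^x$-a.s., $X_t\in K_*$ for all $t>0$ and $t\mapsto F(X_t)$ is GHP-continuous on $(0,\infty)$.
\item For $x\in K$, the limit $\lim_{t\downarrow0}F(X_t)$ exists $\PP^x$-a.s. if and only if $x\in K_*$, and then it equals $F(x)$. In particular, $X$ is a Hunt process on $K_*$ with continuous paths in the strong topology.
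\item Let $Z^n$ be the discrete time down-up chain started at $x^n\in\T_n$, and suppose that $x^n\to x\in K$ weakly. Then, for every $\delta>0$,
\[
\big(\iota Z^n_{\lfloor n^2t\rfloor}\big)_{t\ge\delta}\Longrightarrow\big(F(X_t)\big)_{t\ge\delta}\quad\text{under }\PP^x
\]
in the Skorokhod space of $\M$-valued paths, jointly with the convergence in the weak topology. If $Z^n_0$ has law $\pi_n$, the same holds under $\PP^\pi$ with $\delta=0$.
\end{enumerate}
\end{thm}

\begin{proof}
{\bf Step I:} {\it The paths remain in sublevel sets of $V$.}
By the Markov property at time $\delta$ and Proposition \ref{prop:V},
\begin{equation}\label{eq:nest2}
\sup_{x\in E}\PP^x\Big(\sup_{\delta\le t\le t_1}V(X_t)>R\Big)\le Ce^{t_1}(1+\delta^{-b})/R.
\end{equation}
So, for $x\in K$, the weakly continuous path $X$ stays a.s. in some $[V\le R]$ on each compact subinterval of $(0,\infty)$. By Proposition \ref{prop:V}, (iv), $F(X)$ is continuous on $(0,\infty)$. If $V(x)<\infty$, then \eqref{eq:nest} gives continuity at $0$ as well.

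\medskip
{\bf Step II:} {\it Proof of (iii).}
By Proposition \ref{prop:feller} and Skorokhod's representation theorem, we can realize the continuous time chains $X^n$ and $X$ so that $X^n\to X$ locally uniformly in $E$, a.s. By \eqref{eq:nest2}, both paths stay in $[V\le R]$ during $[\delta,t_1]$, except with a probability which is $O(1/R)$ uniformly in $n$. On this compact set $F$ is uniformly continuous. Therefore
\[
\sup_{\delta\le t\le t_1}d(\iota X^n_t,F(X_t))\to0\quad\text{in probability}.
\]
In the stationary case we use \eqref{eq:nest} and Proposition \ref{prop:V}, (iii) instead, and we may take $\delta=0$.

Finally, $X^n$ is $Z^n$ run by a Poisson clock of rate $r_n\sim n^2$. The time of the $\lfloor n^2t\rfloor$-th ring tends to $t$ locally uniformly in probability. Since the limit is continuous, (iii) follows.

\medskip
{\bf Step III:} {\it If $F(X_t)$ converges $\PP^x$-a.s. as $t\downarrow0$, then $x\in K_*$.}
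By Blumenthal's zero-one law the limit $\xi$ is deterministic. By Step I and \eqref{eq:rate}, we can choose powers of two $n(t)\ge t^{-2}$ so large that an $n(t)$-sample $T$ of $X_t$ satisfies $\iota T\to\xi$ in probability as $t\to0$. By (R), we may suppose that $T$ is grown from an $M$-sample $S_M$ of $x$, where $M=M_t^{n(t)}$. We have $tM\to1$ in probability, so $\mathbf{(H_g)}$ gives
\[
d(\iota S_M,\iota T)\,(1+h(S_M))^{-1/2}\to0\quad\text{in probability}.
\]
Since $h(S_M)\le h(T)+2d(\iota S_M,\iota T)$, it follows first that $h(S_M)$ is tight, and then that $\iota S_M\to\xi$ in probability.

Fix $\eta\in(0,1/2]$ and, given $k$, take $t=(1-\eta/2)/k$. With probability tending to $1$ as $k\to\infty$, we have $(1-\eta)M\le k\le M$ and $h(S_M)\le\operatorname{diam}\xi+1$. Given $M\ge k$, a $k$-sample $S_k$ of $S_M$ has law $x_k$. Proposition \ref{prop:sub}, (ii) yields $\PP(d(\iota S_k,\xi)>C\eta^{1/2})\to0$, with $C$ independent of $\eta$. Thus $x\in K_*$.

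Together with Step I, this shows that $K\cap[V<\infty]\subset K_*$, which completes the proof of (i).

\medskip
{\bf Step IV:} {\it If $x\in K_*$, then $F(X_t)\to\xi:=F(x)$ $\PP^x$-a.s.}
We first note that, for $f\ge0$ on $\T_k$, $a>0$ and $0<\delta\le1$,
\begin{equation}\label{eq:max}
\PP^x\Big(\sup_{\delta\le t\le2\delta}\Phi_f(X_t)\ge a\Big)\le\frac{2(1+r_k)}{a}\sup_{\delta\le t\le3\delta}P_t\Phi_f(x).
\end{equation}
Indeed, let $\sigma$ be the first time $t\ge\delta$ at which $\Phi_f(X_t)\ge a$. The strong Markov property and \eqref{eq:lower} give
\[
\EE^x\int_\delta^{3\delta}\Phi_f(X_t)\,dt\ge a\,\PP^x(\sigma\le2\delta)\int_0^\delta e^{-r_ku}du\ge\frac{a\delta}{1+r_k}\,\PP^x(\sigma\le2\delta).
\]

Fix $\varepsilon>0$. By (S) and Proposition \ref{prop:sub}, (i) with $R=\operatorname{diam}\xi+2\varepsilon$, an $m$-sample $S_m$ of $x$ satisfies
\[
\PP(d(\iota S_m,\xi)>2\varepsilon)\;\PP(d(\iota S_m,\xi)\le\varepsilon)=O(m^{-q})\quad\text{for every }q.
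\]
The second factor tends to $1$, so the first one is $O(m^{-q})$ for every $q$.

For small $\delta$ choose $k=2^J\in[\delta^{-2b},2\delta^{-2b})$. Let $f$ be the indicator of $\{\bs\in\T_k:d(\iota\bs,\xi)>3\varepsilon\}$. We estimate $P_t\Phi_f(x)$ for $t\le3\delta$ by means of (R). With $m_0:=\lceil\delta^{-1/3}\rceil$, Proposition \ref{prop:alg}, (iv) and $\mathbf{(H_g)}$ give
\[
P_t\Phi_f(x)\le(C\delta^{1/3})^{m_0}+\sup_{m\ge m_0}\big[\PP(d(\iota S_m,\xi)>2\varepsilon)+C_{q,\varepsilon,\xi}\,m^{-\kappa q}\big].
\]
As $q$ is arbitrary, this tends to zero faster than every power of $\delta$.

Apply \eqref{eq:max} to $f$ with $a=1/2$, and to $f_j$ with $a=2^{-j}$ for each $j\ge J$. By Proposition \ref{prop:V}, (iii), the latter probabilities add up to at most $C\delta^{-b}\sum_{j\ge J}2^{2j}2^j2^{-4j}\le C\delta^b$. Hence, outside an event of probability $O(\delta)$,
\[
\Phi_f(X_t)<1/2\quad\text{and}\quad g_j(X_t)\le2^{-j}\qquad\text{for all }j\ge J,\ t\in[\delta,2\delta].
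\]
Consider a $k$-sample of such a state $X_t$. With probability greater than $1/2$ it is within $3\varepsilon$ of $\xi$. For small $\delta$, by the first inequality in \eqref{eq:rate}, it is also within $\varepsilon$ of $F(X_t)$ with probability greater than $1/2$. Thus $d(F(X_t),\xi)\le4\varepsilon$ on $[\delta,2\delta]$. The Borel--Cantelli lemma along $\delta=2^{-i}$ completes this step.

We have shown that, started in $K_*$, the strong Markov process $X$ stays in $K_*$ and has strongly continuous paths. It is therefore a Hunt process for the strong topology.
\end{proof}

\begin{rem}
\begin{enumerate}[(i)]
\item Since $E$ is compact, every sequence of initial trees has a subsequence to which Theorem \ref{thm:general}, (iii) applies. The restriction $\delta>0$ cannot be dropped in general, because a comb with $n$ leaves has rescaled diameter of order $n^{1-\gamma}$.
\item The set $K\setminus K_*$ is polar and consists of entrance points. No further entrance points exist. Indeed, if $(\mu_t)_{t>0}$ are probabilities on $K_*$ with $\mu_tP_s=\mu_{t+s}$, then compactness and the Feller property give $\mu_t=\mu P_t$ for a unique law $\mu$ on $K$. This parallels the saturation property in \cite{BCR24}.
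\end{enumerate}
\end{rem}

\section{Alpha-gamma trees and construction of associated diffusions}\label{S:ag}

Let $0<\gamma\le\alpha<1$. Following \cite{CFW09}, we give weights to the elements of a rooted tree:
\begin{enumerate}
\item[-] $1-\alpha$ to each edge which ends in a leaf, and $\gamma$ to every other edge;
\item[-] $(c-1)\alpha-\gamma$ to each branch point with $c$ children.
\end{enumerate}
The kernel $U_n$ attaches a leaf to an element chosen proportionally to its weight. A branch point and the edge below it have joint weight $(c-1)\alpha$. Consequently, the edge below a vertex $v$, together with all elements above $v$, has weight $N(v)-\alpha$. In particular the total weight is $w_n=n-\alpha$.

We let $\T_n$ consist of all trees with $n$ leaves if $\gamma<\alpha$, and of the binary ones if $\gamma=\alpha$. The case $\gamma=\alpha$ is Ford's model, and $\gamma=1-\alpha$ is Marchal's algorithm \cite{Ma08}.

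If $\gamma=1-\alpha$, all edges have the same weight and a vertex of degree $e\ge3$ has weight $(e-2)\alpha-\gamma$. The rule then makes sense for unrooted trees, with total weight $w_n=n-1-\alpha$. We call this the {\it unrooted case} and include it in all statements below.

\begin{prop}\label{prop:Hc}
Condition $\mathbf{(H_c)}$ holds with $r_n=nw_{n-1}$, $n\ge3$.
\end{prop}

\begin{proof}
Every deletion within the family $(\T_n)$ is undone by an insertion of positive weight, so $\pi_n$ has full support. For $n=2$, relation \eqref{eq:comm} is trivial.

Let $n\ge3$, $\bt\in\T_n$, and let $i$ be a leaf with neighbour $u$. Denote by $\bt^i$ the tree with $i$ deleted, and by $e$ the element of $\bt^i$ at which $i$ was attached. Insert a leaf in $\bt$ and then delete $i$. The result is an insertion in $\bt^i$. The elements of $\bt$ which lead to an insertion at $e$ are the following.
\begin{enumerate}
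\item[-] If $u$ has degree $3$: the vertex $u$ and its three edges. Their weight exceeds that of $e$ by $(1-\alpha)+\gamma+(\alpha-\gamma)=1$.
\item[-] Otherwise: the vertex $u$ and the edge of $i$. Their weight exceeds that of $e$ by $\alpha+(1-\alpha)=1$.
\end{enumerate}
The remaining elements of $\bt$ and $\bt^i$ correspond to each other and have equal weights. So the result has law $(w_{n-1}U_{n-1}(\bt^i,\cdot)+\delta_\bt)/w_n$. Deleting the new leaf instead of $i$ gives back $\bt$. Averaging over the $n+1$ leaves, we get
\[
U_nD_{n+1}-I=\frac{nw_{n-1}}{(n+1)w_n}\,(D_nU_{n-1}-I),
\]
which is \eqref{eq:comm}.
\end{proof}

To check $\mathbf{(H_g)}$ we need an estimate for urns. We write $(y)_q:=y(y+1)\cdots(y+q-1)$, so that $(y+1)_q=(y)_q(1+q/y)$.

\begin{prop}\label{prop:urn}
Let $\lambda\in(0,1]$ and $l\ge2$. Let $(Y_j)_{j\ge l}$ be an adapted process with $Y_l=y>0$ and increments in $\{0,1\}$, such that $\PP(Y_{j+1}>Y_j\,|\,\mathcal F_j)=\lambda Y_j/(j-\alpha)$. Then, for integers $q\ge2$ and $l\le n\le2l$,
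\[
\|Y_n-(n/l)^\lambda y\|_q\le C_{q,\lambda}(1+y)^{1/2}.
\]
\end{prop}

\begin{proof}
Put $a_n:=\prod_{j=l}^{n-1}(1+\lambda/(j-\alpha))=(n/l)^\lambda(1+O(1/l))$. Since $\lambda y\le l$, replacing $(n/l)^\lambda$ by $a_n$ causes a bounded error. The martingale $Y_j/a_j$ has increments bounded by $1$, and its predictable quadratic variation up to time $n$ is at most $CY_n$. Moreover,
\[
\EE[(Y_{j+1})_q\,|\,\mathcal F_j]=(Y_j)_q\Big(1+\frac{q\lambda}{j-\alpha}\Big),
\]
so $\|Y_n\|_q\le C(1+y)$. We conclude by Burkholder's inequality \cite[Theorem 21.1]{Bu73}, which states that a martingale $\mathcal M$ starting at $0$ satisfies $\|\mathcal M_n\|_q\le C_q(\|\langle \mathcal M\rangle_n^{1/2}\|_q+\|\max_{j\le n}|\Delta \mathcal M_j|\,\|_q)$.
\end{proof}

\begin{prop}\label{prop:Hg}
Condition $\mathbf{(H_g)}$ holds with $\kappa=\gamma/4$.
\end{prop}

\begin{proof}
We begin with the rooted case. Vertices persist in the growth chain, so the vertex sets $\mathcal V_j$ of $T_j$ increase. We write $H_j,N_j$ for the functions $H,N$ of $T_j$. It is enough to consider integers $q\ge4/\gamma$. In the first three steps $T_l$ is a fixed tree and $l\le n\le2l$. Our aim there is
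\begin{equation}\label{eq:dyadic}
\|d(\iota T_l,\iota T_n)\|_q\le C\,l^{-\gamma/4}(1+h(T_l))^{1/2}.
\end{equation}

{\bf Step I:} {\it The new branches are short.}
Let $G_j(i)$ be the graph distance in $T_j$ from the leaf $i$ to the subtree spanned by the root and the leaves of $T_l$. Put
\[
y_j(i):=G_j(i)+q+1/\gamma,\qquad\Sigma_j:=\sum_i\,(y_j(i))_q.
\]
The distance $G_j(i)$ increases only when one of its edges is subdivided. This has conditional probability at most $\gamma y_j(i)/(j-\alpha)$.

To control the new leaf, we distribute the weight of each element among leaves above it, so that no leaf receives more than $1$. Number the leaves, and give each leaf the weight $1-\alpha$ of its own edge. At a branch point with $c$ children, take the smallest leaf in each of the $c$ subtrees and discard the smallest of these. Share the weight $(c-1)\alpha$ of the branch point and the edge below it equally among the other $c-1$. A leaf receives such a share at most once, namely where it ceases to be the smallest.

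If the insertion takes place at an element below $i$, then the new leaf has distance at most $G_j(i)+1$. Also $(y+1)_q\le2(y)_q$ for $y\ge q$. Therefore
\[
\EE[\Sigma_{j+1}\,|\,\mathcal F_j]\le\Big(1+\frac{q\gamma+2}{j-\alpha}\Big)\Sigma_j.
\]
Since $\Sigma_l\le Cl$ and $n\le2l$, the variable $G:=\max_iG_n(i)$ satisfies $\|G\|_q\le Cl^{1/q}$.

\medskip
{\bf Step II:} {\it Heights and masses of the old vertices.}
Put
\[
\Delta:=\max_{v\in\mathcal V_l}|n^{-\gamma}H_n(v)-l^{-\gamma}H_l(v)|,\qquad\Theta:=l^{-\gamma}\sum_{v\in\mathcal V_l}\Big|\frac{N_n(v)}n-\frac{N_l(v)}l\Big|.
\]
Proposition \ref{prop:urn} applies with $\lambda=\gamma$ to $H_j(v)$ if $v$ is a branch point, and to $H_j(v)-1+(1-\alpha)/\gamma$ if $v$ is a leaf. We sum the $q$-th moments over at most $2l$ vertices and use $\hgt(T_l)\le l^\gamma h(T_l)$. This gives
\[
\|\Delta\|_q\le Cl^{1/q-\gamma}\hgt(T_l)^{1/2}\le Cl^{-\gamma/4}h(T_l)^{1/2}.
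\]
For a branch point $v$, the same proposition applies with $\lambda=1$ to $N_j(v)-\alpha-\gamma$. For a leaf, $N_j(v)=1$. In both cases the term of $v$ in the sum defining $\Theta$ has $L^q$-norm at most $CN_l(v)^{1/2}/l$, and the term of the root vanishes. By \eqref{eq:CS},
\[
\|\Theta\|_q\le Cl^{-\gamma/2}h(T_l)^{1/2}.
\]

{\bf Step III:} {\it Proof of \eqref{eq:dyadic}.}
Let $\varphi:\mathcal V_n\to\mathcal V_l$ send a vertex to its highest ancestor in $\mathcal V_l$. This map is onto. The operation $\wedge$ on $\mathcal V_l$ is the same in $T_l$ and $T_n$. So the distances between points of $\mathcal V_l$ in $\iota T_l$ and in $\iota T_n$ differ by at most $4\Delta$.

An edge of $T_l$ becomes a path of length at most $l^{-\gamma}+2\Delta$ in $\iota T_n$. Hence every vertex $u$ is within $l^{-\gamma}(1+G)+2\Delta$ of $\varphi(u)$. By (G2), the image of the leaf measure of $T_n$ is at $W_1$-distance at most $\Theta$ from the leaf measure of $T_l$. Now (G1) gives
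\[
d(\iota T_l,\iota T_n)\le C\big(\Delta+l^{-\gamma}(1+G)+\Theta^{1/2}\big),
\]
and \eqref{eq:dyadic} follows.

\medskip
{\bf Step IV:} {\it Conclusion.}
Start from $T_m=\bs$ and put $a_i:=\|1+h(T_{2^im})\|_q$. By \eqref{eq:dyadic}, $a_{i+1}\le a_i(1+C2^{-i\gamma/4})$, so $\sup_ia_i\le C(1+h(\bs))$. Summing \eqref{eq:dyadic} over $l=2^im$ proves $\mathbf{(H_g)}$.

In the unrooted case we may assume that $m\ge3$, since $\T_3$ is a singleton. Declare a leaf of $\bs$ to be the root. The growth chain then becomes the rooted one, with one leaf less. For a tree with $j$ leaves, the resulting change of scale and measure contributes at most $C(1+h)/j$ to $d$. Since $h\le2j$, this is at most $Cj^{-1/2}(1+h)^{1/2}$, and the claim follows from the rooted case.
\end{proof}

We next show that, at a fixed time, no information is lost in passing from $X$ to $F(X)$.

\begin{prop}\label{prop:inj}
There is a Borel map $\Gamma:\M\to K$ such that $\Gamma(F(x))=x$ for $\pi$-a.e. $x$.
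\end{prop}

\begin{proof}
Let $(T_n)$ be the growth chain started in $\T_2$, and fix $k$. Let $\beta_n(\varepsilon)$ be the probability that two distinct branch points of a $k$-sample of $T_n$ are at distance less than $\varepsilon$ in $\iota T_n$. We claim that
\begin{equation}\label{eq:sep}
\lim_{\varepsilon\to0}\limsup_n\beta_n(\varepsilon)=0.
\end{equation}
Rooting the chain as above, we only need to treat the rooted case.

For $j\ge m$, let $Q_j$ count the ordered pairs of distinct leaves $i,i'$ of $T_j$ with $i\wedge i'\notin\mathcal V_m$. Given a leaf $i$, the insertions for which the new leaf branches off from $i$ at an existing vertex $u$ have weight $\#\{i':i\wedge i'=u\}-\gamma$. The other insertions subdivide an edge below $i$ and have weight at most $H_j(i)$. Hence
\[
\EE[Q_{j+1}\,|\,\mathcal F_j]\le Q_j+\frac{2(Q_j+j\hgt(T_j))}{j-\alpha}.
\]
We have $Q_m=0$, and $\EE\hgt(T_j)\le Cj^\gamma$ by \eqref{eq:diam}. It follows that
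\[
\EE Q_n/n^2\le C\sum_{j\ge m}j^{\gamma-2}\le Cm^{\gamma-1}.
\]
So all branch points of the sample lie in $\mathcal V_m$, except with probability at most $Ck^2m^{\gamma-1}$.

Consider an edge of $T_m$ between two branch points, and let $Y_j$ be the number of its pieces in $T_j$. It increases with probability $\gamma Y_j/(j-\alpha)$, so it a.s. reaches $2$. From then on,
\[
(Y_j-1)^{-1}\prod_{i=m}^{j-1}\Big(1-\frac\gamma{i-\alpha}\Big)^{-1}
\]
is a non-negative martingale, hence a.s. bounded. Therefore $\inf_jj^{-\gamma}Y_j>0$ a.s. Letting $\varepsilon\to0$ and then $m\to\infty$ proves \eqref{eq:sep}.

A tree with labelled leaves is determined by its subtrees on four leaves, the root being counted as a leaf. Let $\varrho$ be the metric of $\iota T_n$. The shape of the sample is thus determined by which of the numbers
\[
\varrho(i_1,i_3)+\varrho(i_2,i_4)-\varrho(i_1,i_2)-\varrho(i_3,i_4)
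\]
are positive, where $i_1,\dots,i_4$ are distinct points among the sampled leaves and the root. The absolute value of each such number is zero or twice the distance between two branch points of the sample.

Fix $\bs\in\T_k$. Write the indicator that the sample has shape $\bs$ as a polynomial in these indicators of positivity, and replace $1_{(0,\infty)}(u)$ by $(u^+/\varepsilon)\wedge1$. Integration over $k$ independent points gives a continuous function $\Psi_\varepsilon$ on $\M$, bounded uniformly in $\varepsilon$, such that
\[
\EE\,|(T_n)_k(\bs)-\Psi_\varepsilon(\iota T_n)|\le C_k(\beta_n(\varepsilon)+1/n).
\]
By Theorem \ref{thm:general}, (iii), $(T_n,\iota T_n)$ converges in law to $(x,F(x))$ with $x\sim\pi$. So \eqref{eq:sep} shows that $\Psi_\varepsilon(F(x))\to x_k(\bs)$ in $L^1(\pi)$. Each of the countably many coordinates of $x$ is therefore $\pi$-a.s. a Borel function of $F(x)$.
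\end{proof}

The limit law of $\iota T_n$ is that of the {\it alpha-gamma continuum tree} \cite{CFW09,HM12}. For $\gamma=1-\alpha$ this tree is a constant multiple of the stable tree of index $1/\alpha$ \cite{Ma08,CH13}. We can now state the main result.

\begin{thm}\label{thm:ag}
Let $0<\gamma\le\alpha<1$, and consider the rooted alpha-gamma down-up chain, or the unrooted one if $\gamma=1-\alpha$. Then all assertions of Theorem \ref{thm:general} hold. Moreover:
\begin{enumerate}[(i)]
\item For every $x\in K$, the process $(F(X_t))_{t>0}$ is under $\PP^x$ a time-homogeneous Markov process of compact measured real trees with continuous paths. Its transition kernels do not depend on $x$.
\item Under $\PP^\pi$, the process $(F(X_t))_{t\ge0}$ is a stationary continuous Markov process, and its marginal law is that of the alpha-gamma continuum tree. The law of $F(X_t)$ under $\PP^x$ converges to this law in total variation as $t\to\infty$, uniformly in $x\in K$.
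\end{enumerate}
\end{thm}

\begin{proof}
Theorem \ref{thm:general} applies by Propositions \ref{prop:Hc} and \ref{prop:Hg}. Since $P_t(x,\cdot)\ll\pi$, Proposition \ref{prop:inj} gives $X_t=\Gamma(F(X_t))$ a.s. for each $t>0$, and also for $t=0$ under $\PP^\pi$. Hence $F(X)$ is Markov, with kernels $(\xi,B)\mapsto P_t(\Gamma(\xi),F^{-1}(B))$. The stationary marginal is identified by Theorem \ref{thm:general}, (iii). The convergence follows from Proposition \ref{prop:feller}, (ii).
\end{proof}

\subsection{Application to the Aldous chain}

For $\alpha=\gamma=1/2$ the trees are binary, all edges have weight $1/2$, and branch points have weight $0$. The down-up chain is then the Aldous chain, and $\pi_n$ is the law of the shape of a uniform leaf-labelled binary tree.

\begin{coro}\label{coro:aldous}
Consider the rooted or the unrooted Aldous chain on $n$ leaves, with edge lengths $n^{-1/2}$, the uniform measure on the leaves, and $n^2$ steps per unit time.
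\begin{enumerate}[(i)]
\item In stationarity it converges, in the Skorokhod space of GHP-valued paths on $[0,\infty)$, to the continuous Markov process $F(X)$. The marginal of this process is a multiple of the Brownian continuum random tree.
\item From any weakly convergent sequence of initial trees, it converges to $F(X)$ on $[\delta,\infty)$ for every $\delta>0$.
\item $X$ is a Hunt process on $K_*$ for the strong topology. The set $K_*$ consists exactly of the states from which $F(X)$ has an a.s. limit at time zero.
\item Up to constant factors in time and distance, $X$ is the diffusion of \cite{LMW20} in the unrooted case. In the rooted case, $F(X)$ under $\PP^\pi$ is the Aldous diffusion of \cite{FPRW23}.
\end{enumerate}
\end{coro}

\begin{proof}
Assertions (i)--(iii) are special cases of Theorem \ref{thm:ag}. It is proved in \cite{LMW20} that the unrooted chain converges, in the topology of sampled shapes, to the diffusion constructed there. It is proved in \cite{FPRW23} that the stationary rooted chain converges to their process in the sense of finite dimensional distributions in the GHP topology. Assertion (iv) follows by uniqueness of limits.
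\end{proof}

\begin{rem}
The results quoted from \cite{LMW20,FPRW23} are used only in (iv). That assertion shows that the process of \cite{FPRW23} is the image under $F$ of the rooted counterpart of the diffusion of \cite{LMW20}. By \cite{FPRW23} this image is not strong Markov. Hence the word ``Markov'' in Theorem \ref{thm:ag} cannot in general be replaced by ``strong Markov'', and the state space of the Hunt process has to retain the sampled shapes as well as the metric.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ADH13} R. Abraham, J.-F. Delmas, P. Hoscheit, A note on the Gromov--Hausdorff--Prokhorov distance between (locally) compact metric measure spaces, {\it Electron. J. Probab.} 18 (2013).

\bibitem{Al93} D. Aldous, The continuum random tree III, {\it Ann. Probab.} 21 (1993).

\bibitem{Al99} D. Aldous, Open problem on a diffusion on continuum trees, author's web page, 1999.

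\bibitem{Al00} D. Aldous, Mixing time for a Markov chain on cladograms, {\it Combin. Probab. Comput.} 9 (2000).

\bibitem{BCR24} L. Beznea, I. C\^impean, M. R\"ockner, Construction of Hunt processes by the Lyapunov method and applications to generalized Mehler semigroups, arXiv preprint, 2024.

\bibitem{BO09} A. Borodin, G. Olshanski, Infinite-dimensional diffusions as limits of random walks on partitions, {\it Probab. Theory Related Fields} 144 (2009).

\bibitem{Bu73} D. L. Burkholder, Distribution function inequalities for martingales, {\it Ann. Probab.} 1 (1973).

\bibitem{CFW09} B. Chen, D. Ford, M. Winkel, A new family of Markov branching trees: the alpha-gamma model, {\it Electron. J. Probab.} 14 (2009).

\bibitem{CH13} N. Curien, B. Haas, The stable trees are nested, {\it Probab. Theory Related Fields} 157 (2013).

\bibitem{EG93} S. N. Ethier, R. C. Griffiths, The transition function of a Fleming--Viot process, {\it Ann. Probab.} 21 (1993).

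\bibitem{EK86} S. N. Ethier, T. G. Kurtz, {\it Markov Processes: Characterization and Convergence}, Wiley, 1986.

\bibitem{FR} V. F\'eray, K. Rivera-Lopez, Up-down chains and scaling limits: application to permuton- and graphon-valued diffusions, preprint.

\bibitem{FPRW23} N. Forman, S. Pal, D. Rizzolo, M. Winkel, The Aldous diffusion: a stationary evolution of the Brownian CRT, arXiv preprint, 2023.

\bibitem{Fu09} J. Fulman, Commutation relations and Markov chains, {\it Probab. Theory Related Fields} 144 (2009).

\bibitem{Ga} R. Gambelin, The stable algebraic measure tree diffusion, preprint.

\bibitem{HM12} B. Haas, G. Miermont, Scaling limits of Markov branching trees with applications to Galton--Watson and random unordered trees, {\it Ann. Probab.} 40 (2012).

\bibitem{Ho63} W. Hoeffding, Probability inequalities for sums of bounded random variables, {\it J. Amer. Statist. Assoc.} 58 (1963).

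\bibitem{LMW20} W. L\"ohr, L. Mytnik, A. Winter, The Aldous chain on cladograms in the diffusion limit, {\it Ann. Probab.} 48 (2020).

\bibitem{Ma08} P. Marchal, A note on the fragmentation of a stable tree, {\it Fifth Colloquium on Mathematics and Computer Science}, DMTCS Proc., 2008.

\bibitem{Mi09} G. Miermont, Tessellations of random maps of arbitrary genus, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009).

\bibitem{NW20} J. Nussbaumer, A. Winter, The algebraic $\alpha$-Ford tree under evolution, arXiv preprint, 2020.

\bibitem{Sc02} J. Schweinsberg, An $O(n^2)$ bound for the relaxation time of a Markov chain on cladograms, {\it Random Structures Algorithms} 20 (2002).

\bibitem{So} F. S{\o}rensen, A down-up chain with persistent labels on multifurcating trees, arXiv preprint, 2020.

\end{thebibliography}

\end{document}
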